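\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=.4em}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\XX}{\mathcal X}
\newcommand{\WW}{\mathcal W}
\newcommand{\p}{\mathfrak p}
\newcommand{\cond}{\mathfrak f}

\title[The maximal order of quadratic $L$-functions]
{The maximal order of quadratic $L$-functions over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the size of the largest central values of quadratic
$L$-functions over $\F_q(t)$, where $q$ is odd and fixed. Among the
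characters of conductor norm at most $X$,
\[
 \max_\chi L\left(\frac12+\frac A{\log_2X},\chi\right)
 =\exp\left\{\left(\frac{\log(1+e^{-2A})}2+o(1)\right)
       \frac{\log X}{\log_2X}\right\}
\]
for each fixed $A\geq0$. The upper bound given by the Riemann hypothesis
is therefore attained, constant included, and the function field analogue
of the Farmer--Gonek--Hughes conjecture is false. Over every global
function field of odd characteristic we find the maximal order at each
fixed $1/2<\sigma<1$, and the analogue of Montgomery's conjecture fails
as well. For $A>0$ we obtain values of size $\exp\{(\log X)^{1-o(1)}\}$
over every such field, and also with prime conductor over $\F_q(t)$.
Finally, values larger than the random model predicts occur in the
hyperelliptic ensemble of every large degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask how large a quadratic $L$-function of conductor at most $X$ can
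be at and near the central point. Resonance produces values whose
logarithm is $(\log X)^{1/2+o(1)}$, while the Riemann hypothesis permits
$(\log X)^{1+o(1)}$. Farmer, Gonek and Hughes \cite[Conjecture~C]{FGH}
predict that the smaller exponent is correct, and more precisely that
\begin{equation}\label{eq:FGH}
 \max_\chi L(1/2,\chi)=\exp\bigl\{(1+o(1))\sqrt{\log X\log_2X}\bigr\}.
\end{equation}
Here $\log_j$ is the $j$th iterate of the natural logarithm. We show that
over function fields the larger exponent is correct. Over a rational
function field we obtain an asymptotic formula for the logarithm of the
maximum. All the results are unconditional.

Fix an odd prime power $q$ and a global function field $F=\F_q(C)$ with
constant field $\F_q$. Let $\XX_F(X)$ be the set of characters $\chi$ of
geometric quadratic extensions of $F$ whose conductor satisfies
$q^{\deg\cond_\chi}\leq X$. When $F=\F_q(t)$ and $D$ is monic and
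squarefree, $\chi_D$ denotes the character of $F(\sqrt D)/F$. Put
\[
 \sigma_A(X)=\frac12+\frac A{\log_2X}.
\]

\begin{theorem}\label{thm:central}
Let $F=\F_q(t)$ and fix $A_0\geq0$. As $X\to\infty$, uniformly for
$0\leq A\leq A_0$,
\[
 \max_{\chi\in\XX_F(X)}L(\sigma_A(X),\chi)
 =\exp\left\{\left(\frac{\log(1+e^{-2A})}2+o(1)\right)
       \frac{\log X}{\log_2X}\right\}.
\]
The lower bound holds for a single character $\chi_D$, independent of
$A$, with $D=t^{\ell+1}+t$ of odd degree.
\end{theorem}

The limit is taken over all real $X$, not along a subsequence. At $A=0$
the constant is $(\log2)/2$, which is the constant of Chandee and
Soundararajan \cite{CS}. It cannot be lowered by any argument that also
applies to quadratic characters of $\F_q(t)$.

The extremal polynomials have many prime factors, and their
$L$-functions have zeros of very high multiplicity. To the right of the
centre, neither feature is needed to reach the exponent $1$, and the
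base curve need not be rational. Let $\Omega(X)\subset\XX_{\F_q(t)}(X)$
consist of the characters $\chi_P$ with $P$ monic, irreducible and of odd
degree. This is the prime family of \cite{DM,DongLiu,Hossain} over
$\F_q(t)$.

\begin{theorem}\label{thm:count}
Fix $F$ and $A_0>0$. There is a constant $c>0$ such that the following
assertions hold whenever $X$ is large and
\[
 0<\delta\leq\frac{A_0}{\log_2X},\qquad
 \sqrt{\log X}\leq V\leq\frac{c\,\delta\log X}{\log_2X\,\log(1/\delta)}.
\]
\begin{enumerate}
\item One has
\[
 \#\{\chi\in\XX_F(X):L(1/2+\delta,\chi)\geq e^V\}
 \geq\exp\left\{\frac{c\log X}{V\log_2X}\right\}.
\]
\item The same bound holds with $\XX_F(X)$ replaced by $\Omega(X)$.
\end{enumerate}
\end{theorem}

For fixed $A>0$, both families therefore satisfy
\[
 \frac{\log X}{(\log_2X)^2\log_3X}\ll
 \max_\chi\log L(\sigma_A(X),\chi)\ll\frac{\log X}{\log_2X}.
\]
The size in \eqref{eq:FGH} is already exceeded at distance
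$(\log X)^{-1/2+\varepsilon}$ from the centre.

At a fixed point $1/2<\sigma<1$, the analogue of Montgomery's conjecture
\cite{Montgomery} asserts that the maximum of $\log L(\sigma,\chi)$ has
order $(\log X)^{1-\sigma}(\log_2X)^{-\sigma}$. The true power of
$\log X$ is twice as large.

\begin{theorem}\label{thm:strip}
Fix $F$ and $1/2<\sigma<1$. For all large $X$ the following estimates hold.
\begin{enumerate}
\item $\displaystyle\max_{\chi\in\XX_F(X)}\log L(\sigma,\chi)
 \asymp\frac{(\log X)^{2-2\sigma}}{\log_2X}$.
\item $\displaystyle\max_{\chi\in\XX_F(X)}\ \max_{\tau\in\mathbb R}
 \log|L(1/2+i\tau,\chi)|\asymp\frac{\log X}{\log_2X}$.
\item $\displaystyle\max_{\chi\in\Omega(X)}\log L(\sigma,\chi)
 \gg\frac{(\log X)^{2-2\sigma}}{(\log_2X)^{3-2\sigma}}$.
\end{enumerate}
\end{theorem}

So far only an upper bound has been imposed on the conductor, as in
\cite{FGH}. The predicted exponents $1-\sigma$ and $1/2$ are still
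exceeded when its degree is prescribed.

\begin{theorem}\label{thm:every-degree}
Fix $1/2<\sigma<1$. For every sufficiently large integer $n$ there is a
monic squarefree $D\in\F_q[t]$ of degree $n$ such that
\[
 \log L(\sigma,\chi_D)\gg\frac{n^{4(1-\sigma)/3}}{(\log n)^2},\qquad
 \max_{\tau\in\mathbb R}\log|L(1/2+i\tau,\chi_D)|
 \gg\frac{n^{2/3}}{(\log n)^2}.
\]
\end{theorem}

These results have three limitations. The constructions use the
Frobenius endomorphism, so they do not decide the conjectures over number
fields. The point $1/2$ itself is treated only in
Theorem~\ref{thm:central}, and its maximum remains undetermined for prime
conductors, for a general prescribed degree, and over curves of positive
genus. Lastly, we produce only $X^{o(1)}$ characters, which is consistent
with the random model holding outside a thin set.

\subsection{Earlier work}

The known lower bounds near the centre come from the resonance method of
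Soundararajan \cite{Sound}, in the form developed by Bondarenko and Seip
\cite{BS}. They have the shape $\exp\{c\,\mathcal V(X)\}$, where
$\mathcal V(X)=\sqrt{\log X\log_3X/\log_2X}$. Darbar and Maiti \cite{DM}
proved such a bound for prime conductors over $\F_q(t)$. Dong and Liu
\cite[Theorem~1.3]{DongLiu}, whose paper is our starting point, obtained
$c=e^{-A}+o(1)$ at $\sigma_A$ over every $F$, for $X^{1-o(1)}$
characters. Hossain \cite{Hossain} gives a larger constant over
$\F_q(t)$. In the strip, bounds of Montgomery's order are due to Lumley
\cite{Lumley} and Hossain \cite{Hossain}. The heuristics of \cite{FGH}
have been carried over to function fields, for prime conductors in
\cite[Remark~1]{DM} and for the argument of the $L$-function in
\cite{AGK}.

The upper bounds in our theorems are not new in substance. They are
analogues of the estimates of Chandee and Soundararajan \cite{CS} and of
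Carneiro and Chandee \cite{CC}. Function field versions appear in
\cite{AT,BCDGL,CDDIR,Florea}. We include a short proof for a general base
curve. Table~\ref{tab:comparison} compares the lower bounds.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.25}
\caption{Lower bounds for $\max\log L$ over function fields.}
\label{tab:comparison}
\begin{tabular}{@{}llll@{}}
\toprule
Point & Family & Earlier order & This paper\\
\midrule
$\sigma_A$, $A\geq0$ & $\F_q(t)$ & $\mathcal V(X)$
 & $\log X/\log_2X$, sharp constant\\
$\sigma_A$, $A>0$ & any $F$, or $\Omega$ & $\mathcal V(X)$
 & $\log X/((\log_2X)^2\log_3X)$\\
fixed $\sigma$ & any $F$ & $(\log X)^{1-\sigma+o(1)}$ over $\F_q(t)$
 & $(\log X)^{2-2\sigma}/\log_2X$, sharp order\\
fixed $\sigma$ & $\Omega$ & $(\log X)^{1-\sigma+o(1)}$
 & $(\log X)^{2-2\sigma}/(\log_2X)^{3-2\sigma}$\\
\bottomrule
\end{tabular}
\end{table}

Several ingredients are classical. The curve $y^2=t^Q+t$ is a standard
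quotient of the Hermitian curve, and is maximal over $\F_{Q^2}$.
Stepanov \cite{Stepanov} used polynomials of this kind, and products of
two factors related by Frobenius, to obtain large character sums. The
closest precedent for our conclusion is the theorem of Ulmer \cite{Ulmer},
following Tate and Shafarevich \cite{TS}, that the explicit formula bound
for ranks of elliptic curves is sharp over function fields. Li \cite{Li}
transferred Frobenius eigenvalues along maps of hyperelliptic curves to
produce central zeros. Irreducible polynomials built from Dickson
polynomials are studied in \cite{GM}, and the positivity step in
Section~\ref{sec:strip} is the one behind Plotkin's bound for codes.

\subsection{Outline of the proof}

Let $Q=q^\nu$. The polynomial $t^Q+t$ maps $\F_{Q^2}$ into $\F_Q$, all of
whose elements are squares in $\F_{Q^2}$. A character of conductor degree
about $Q$ can thus equal $1$ at almost all the $Q^2/(2\nu)$ primes of
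degree $2\nu$. These primes contribute about $Q^{2-2\sigma}/(2\nu)$ to
$\log L(\sigma,\chi)$. The task is to show that the other degrees do not
cancel this contribution.

For Theorem~\ref{thm:central} we locate the zeros exactly. Using only the
degrees $q^\nu$ would lose a factor of up to $q$ for general $X$. We
therefore pass to quotient curves, indexed by odd divisors of $q^\nu-1$,
and show that these divisors are flexible enough to approximate any
degree. For the other theorems we average over polynomials $E(h(t))$,
where $h$ sends a positive proportion of $\F_{Q^2}$ into $\F_Q$. The bias
in degree $2\nu$ is common to all $E$ and survives the average. Taking
for $h$ a Dickson polynomial allows $E(h(t))$ to be irreducible.

Sections~\ref{sec:family}--\ref{sec:bounds} contain the analytic
preparation, and Section~\ref{sec:divisors} the result on divisors.
The four theorems are proved in order in
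Sections~\ref{sec:central}--\ref{sec:every}. Implied constants may depend
on $F$ and on the fixed parameters $A_0$ and $\sigma$. The symbol
$\log_q$ always means the logarithm to base $q$. Except in
Section~\ref{sec:every}, we write $n=\log_qX$.

\section{The quadratic family}\label{sec:family}

We use Weil's theorem in the following form; see \cite[Chapter~9]{Rosen}.
If $\chi$ belongs to a geometric quadratic extension of $F$ and $g_C$ is
the genus of $C$, then there are real numbers $\theta_j$ with
\begin{equation}\label{eq:weil}
 L(s,\chi)=\prod_{j=1}^d(1-e^{i\theta_j}q^{1/2-s}),\qquad
 d=2g_C-2+\deg\cond_\chi.
\end{equation}
The Euler product is over all places, with $\chi(\p)=0$ at the ramified
ones. The polynomial in \eqref{eq:weil} has real coefficients, so
$L(\sigma,\chi)>0$ for $\sigma>1/2$. Put
\[
 \psi_k(\chi)=\sum_{\deg\p\mid k}\deg\p\cdot\chi(\p)^{k/\deg\p}
 =-q^{k/2}\sum_{j=1}^de^{ik\theta_j}.
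\]
The two expressions give
\begin{equation}\label{eq:psi-bounds}
 |\psi_k(\chi)|\leq\#C(\F_{q^k})\ll q^k,\qquad
 |\psi_k(\chi)|\leq dq^{k/2}.
\end{equation}
For $\sigma=1/2+\delta>1/2$ we have
$\log L(\sigma,\chi)=\sum_{k\geq1}\psi_k(\chi)/(kq^{k\sigma})$.
Since $q^\delta-1\geq\delta$, every integer $K\geq1$ satisfies
\begin{equation}\label{eq:truncation}
 \left|\log L(\sigma,\chi)-\sum_{k\leq K}
       \frac{\psi_k(\chi)}{kq^{k\sigma}}\right|
 \leq\frac{dq^{-K\delta}}{K\delta}.
\end{equation}

Fix $x\in F$ with $F/\F_q(x)$ finite and separable, of degree $\gamma$.
We take $x=t$ when $F=\F_q(t)$. Let $U\subset C$ be the complement of the
poles of $x$. For monic squarefree $D\in\F_q[t]$, let $\chi_D$ be the
character of $F(\sqrt{D(x)})/F$. Write $\eta_k$ for the quadratic
character of $\F_{q^k}$, with $\eta_k(0)=0$. We shall often use
\begin{equation}\label{eq:eta}
 \eta_k(a)=\eta_e(a)^{k/e}\qquad(e\mid k,\ a\in\F_{q^e}).
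\end{equation}

\begin{lemma}\label{lem:family}
Let $D$ be monic and squarefree, of degree sufficiently large in terms of
$F$ and $x$. Then $\chi_D$ belongs to a geometric quadratic extension,
$\deg\cond_{\chi_D}\leq2\gamma\deg D$, and
\begin{equation}\label{eq:points}
 \psi_k(\chi_D)=\sum_{z\in U(\F_{q^k})}\eta_k\bigl(D(x(z))\bigr)+O(1)
\end{equation}
uniformly in $D$ and $k$. Two coprime polynomials of this kind define
different characters.
\end{lemma}

\begin{proof}
A zero of $D(x)$ is simple unless it is one of the finitely many
ramification points of $x$. If $\deg D$ is large, there is a simple zero,
so the extension is ramified and hence geometric. As $q$ is odd, the
conductor is the sum of the places where $D(x)$ has odd order. Its degree
is at most $\gamma\deg D+\gamma$.

Let $\p$ be a place of degree $e\mid k$ at which $D(x)$ is a unit. It
corresponds to $e$ points $z\in U(\F_{q^k})$, and
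$\chi_D(\p)=\eta_e(D(x(z)))$ for each of them. By \eqref{eq:eta}, it
contributes equally to both sides of \eqref{eq:points}. Simple zeros
contribute to neither side. The poles and the multiple zeros account for
$O(1)$ points. For the last assertion, apply the first to the product of
the two polynomials.
\end{proof}

\section{Averages of characters}\label{sec:averages}

Let $m$ be a large integer and put $K=\lfloor m/4\rfloor$. Let $\ell$ be
an odd divisor of $q^m-1$ with $\ell\leq q^{K/2}$. The case $\ell=1$ will
suffice except for prime conductors. Fix a generator $\omega_0$ of
$\F_{q^m}^\times$, and for $w\in\F_{q^m}^\times$ put
\[
 \omega_w=\omega_0w^\ell,\qquad \beta_w=\omega_w+\omega_w^{-1}.
\]
Let $E_w$ be the minimal polynomial of $\beta_w$ over $\F_q$. A given
value of $\beta_w$ arises from at most $2\ell$ elements $w$, and a given
polynomial $E_w$ from at most $2\ell m$.

Let $\WW$ be obtained from $\F_{q^m}^\times$ by deleting every $w$ with
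$\deg E_w<m$, and possibly up to $q^{m/2}$ further elements. The proper
subfields of $\F_{q^m}$ containing $\F_q$ have at most $2q^{m/2}$ elements
in total. Hence $|\WW|=q^m+O(\ell q^{m/2})$.

For a nonconstant monic $h\in\F_q[t]$ and even $k$, define
\[
 Z_k(h)=\{z\in U(\F_{q^k}):h(x(z))\in\F_{q^{k/2}}\}.
\]
For odd $k$, let $Z_k(h)$ be empty.

\begin{proposition}\label{prop:average}
Let $B\in\F_q[t]$ be monic, and suppose that $D_w=B(t)E_w(h(t))$ is
squarefree for every $w\in\WW$. Let $\Delta$ be the common degree of these
polynomials. Uniformly for $\sigma=1/2+\delta>1/2$,
\[
 \frac1{|\WW|}\sum_{w\in\WW}\log L(\sigma,\chi_{D_w})
 =\sum_{k\leq K}\frac1{kq^{k\sigma}}
   \sum_{z\in Z_k(h)}\eta_k\bigl(B(x(z))\bigr)
  +O\left(1+\frac{\Delta q^{-K\delta}}{m\delta}\right).
\]
\end{proposition}

\begin{proof}
Let $k\leq K$, and let $a\in\F_{q^k}$ have minimal polynomial $R$, of
degree $e$. Then $E_w(a)\ne0$, because $e<m$. The quotient $k/e$ is even
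exactly when $k$ is even and $a\in\F_{q^{k/2}}$. In that case
\eqref{eq:eta} gives $\eta_k(E_w(a))=1$ for every $w\in\WW$.

Suppose that $k/e$ is odd. Taking norms to $\F_q$, we find
\[
 \eta_k(E_w(a))
 =\eta_1\Bigl(\prod_{i=1}^e\prod_{j=1}^m(a^{q^i}-\beta_w^{q^j})\Bigr)
 =\eta_1(-1)^{em}\eta_m(R(\beta_w)).
\]
Moreover $\eta_m(R(\beta_w))=\eta_m(G(w))$, where
\[
 G(w)=\omega_w^{2e}R(\beta_w)
 =\omega_w^e\prod_{i=1}^e(\omega_w^2-a^{q^i}\omega_w+1).
\]
This is a polynomial in $w$ over $\F_{q^m}$ with at most $2\ell e+1$
distinct roots. If $a\ne\pm2$, it has a simple nonzero root, since $\ell$
is prime to $q$. If $a=\pm2$, the root $w=0$ has odd multiplicity $\ell$.
Thus $G$ is not a constant times a square. For such a polynomial with $b$
distinct roots, Weil's bound \cite[Theorem~5.41]{LN} states that
$|\sum_{w\in\F_{q^m}}\eta_m(G(w))|\leq(b-1)q^{m/2}$. Consequently
\[
 \frac1{|\WW|}\sum_{w\in\WW}\eta_k(E_w(a))\ll\ell Kq^{-m/2}\ll q^{-K}.
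\]

Apply these two cases with $a=h(x(z))$ in \eqref{eq:points}. There are
$O(q^K)$ points $z$, so the mean of $\psi_k(\chi_{D_w})$ equals
$\sum_{z\in Z_k(h)}\eta_k(B(x(z)))+O(1)$. The proposition now follows
from \eqref{eq:truncation}, in which $d\ll\Delta$.
\end{proof}

\section{Bounds from the Riemann hypothesis}\label{sec:bounds}

\begin{lemma}\label{lem:upper}
Uniformly for $\chi\in\XX_F(X)$, the following assertions hold.
\begin{enumerate}
\item For $0\leq A\leq A_0$ and real $\tau$,
\[
 \log|L(\sigma_A(X)+i\tau,\chi)|
 \leq\left(\frac{\log(1+e^{-2A})}2+o(1)\right)\frac{\log X}{\log_2X}.
\]
\item For fixed $1/2<\sigma<1$, one has
$\log L(\sigma,\chi)\ll(\log X)^{2-2\sigma}/\log_2X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\alpha_j=e^{i\theta_j}q^{-i\tau}$ and $p_k=\sum_j\alpha_j^k$. Let
$N\geq1$ and $b=1+2\sum_{1\leq k<N}|p_k|$. By \eqref{eq:psi-bounds},
$b\ll q^{N/2}$. In the unit disc, the function
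\[
 H(z)=\sum_{j=1}^d\frac{1+\alpha_jz}{1-\alpha_jz}
       +b-2\sum_{1\leq k<N}p_kz^k
     =d+b+2\sum_{k\geq N}p_kz^k
\]
has positive real part. Hence $(H-d-b)/(H+d+b)$ maps the disc into itself
and vanishes to order at least $N$ at zero. By Schwarz's lemma its modulus
is at most $|z|^N$. For $0\leq y<1$ it follows that
$\Re H(y)\geq(d+b)(1-y^N)/(1+y^N)$, that is,
\[
 -\Re\sum_{k\geq N}p_ky^k\leq(d+b)\frac{y^N}{1+y^N}.
\]
Divide by $y$ and integrate from $0$ to $r=q^{1/2-\sigma}$. Restoring the
terms $k<N$, we obtain
\[
 \log|L(\sigma+i\tau,\chi)|\leq\frac dN\log(1+r^N)+O(q^{N/2})
\]
for $\sigma>1/2$, and by continuity for $\sigma=1/2$. Take
$N=\lfloor2\log_qn-4\log_q\log n\rfloor$. Then
$q^{N/2}\leq n/(\log n)^2$ and $d/N\leq(1/2+o(1))\log X/\log_2X$. At
$\sigma=\sigma_A(X)$ we have $r^N=e^{-2A}+o(1)$. This proves (i).

For (ii), use \eqref{eq:truncation} with $K=\lfloor2\log_qn\rfloor$ and
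the bound $\psi_k(\chi)\ll q^k$.
\end{proof}

In the other direction, a single large value of $\psi_k$ forces a large
value somewhere on the critical line.

\begin{lemma}\label{lem:coefficient}
For $\chi\in\XX_F(X)$ and $k\geq1$,
\[
 \max_{\tau\in\mathbb R}\log|L(1/2+i\tau,\chi)|
 \geq\frac{\psi_k(\chi)}{2kq^{k/2}}.
\]
\end{lemma}

\begin{proof}
As a function of $\phi=\tau\log q$, the logarithm is integrable and has
Fourier series $\sum_{j\geq1}\psi_j(\chi)\cos(j\phi)/(jq^{j/2})$.
Integrate it against the probability measure
$(1+\cos k\phi)\,d\phi/2\pi$ on $[0,2\pi]$.
\end{proof}

\section{Odd divisors of \texorpdfstring{$q^\nu-1$}{q\^{}nu-1}}
\label{sec:divisors}

We need a divisor $\ell$ of $q^\nu-1$ of almost exactly prescribed size,
with odd cofactor, and with $\nu$ hardly larger than $\log_q\ell$. The
cofactor will be a product of cyclotomic values. One group of factors
fixes its approximate size, and a bounded number of others make the fine
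adjustment.

\begin{proposition}\label{prop:divisors}
For every large real $n$ there are a positive integer $\nu$ and a divisor
$\ell$ of $q^\nu-1$ such that $(q^\nu-1)/\ell$ is odd and
\[
 \ell\leq n-2,\qquad \ell=(1+o(1))n,\qquad \nu=(1+o(1))\log_qn.
\]
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$. We claim that for every large $y$ there are $\nu$ and
an odd divisor $c$ of $q^\nu-1$ with
\begin{equation}\label{eq:claim}
 y\leq\nu\leq(1+\varepsilon)y,\qquad |\nu-\log_qc-y|\leq\varepsilon.
\end{equation}
Taking $y=\log_qn-2\varepsilon$ and $\ell=(q^\nu-1)/c$ then gives
$(1-o(1))q^{-3\varepsilon}n\leq\ell\leq q^{-\varepsilon}n$. The
proposition follows on letting $\varepsilon$ tend to zero slowly.

Let $\Phi_k$ be the $k$th cyclotomic polynomial and put
$\vartheta=\log_q(q-1)$. This number is irrational, since $q$ and $q-1$
are coprime and exceed one. If $\lambda$ is an odd prime and
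$v=2^i3^j$, then
\[
 \Phi_\lambda(q)=1+q+\dots+q^{\lambda-1},\qquad
 \Phi_{6v}(q)=q^{2v}-q^v+1.
\]
Both integers are odd, and
\begin{equation}\label{eq:cyclotomic}
 \log_q\Phi_\lambda(q)=\lambda-\vartheta+O(q^{-\lambda}),\qquad
 \log_q\Phi_{6v}(q)=2v+O(q^{-v}).
\end{equation}

Fix a power of two $T$, large in terms of $\varepsilon$. Choose $J$ so
that every real number lies within $\varepsilon/2$, modulo $2T$, of some
$j(1-\vartheta)$ with $0\leq j\leq J$. Choose distinct primes
$\lambda_1,\dots,\lambda_J\equiv1\pmod{2T}$, and put
\[
 M=\lambda_1\cdots\lambda_J,\qquad
 \rho=\min\{\varepsilon/2,1/(12M)\}.
\]
None of these choices depends on $y$.

Since $\log3/\log2$ is irrational, the ratio of consecutive integers of
the form $u=2^a3^b$, with $a\geq1$ and $b\geq0$, tends to one. For large
$y$ we may thus choose such a $u$ with
\[
 (1+\rho)y\leq\nu\leq(1+2\rho)y,\qquad\text{where }\nu=6TMu.
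\]
Now $\sum_{i\leq j}(\lambda_i-\vartheta)\equiv j(1-\vartheta)\pmod{2T}$.
Hence there are $j\leq J$ and an integer $u'$ such that
\begin{equation}\label{eq:fine}
 \Bigl|\nu-y-\sum_{i\leq j}(\lambda_i-\vartheta)-2Tu'\Bigr|
 \leq\frac\varepsilon2.
\end{equation}
We have $\rho y\leq\nu-y\leq2\rho y$ and $2Tu=\nu/(3M)\geq4\rho y$.
Therefore $0\leq u'\leq u$ once $y$ is large.

If $e<u$ divides $u$, then $2e$ or $3e/2$ is again a divisor of $u$.
Consecutive divisors thus have ratio at most two, and the greedy algorithm
writes $u'$ as the sum of a set $\mathcal E$ of distinct divisors of $u$.
Put
\[
 c=\prod_{i\leq j}\Phi_{\lambda_i}(q)\prod_{e\in\mathcal E}\Phi_{6Te}(q).
\]
The indices are distinct divisors of $\nu$, so $c$ is an odd divisor of
$q^\nu-1$. By \eqref{eq:cyclotomic},
\[
 \log_qc=\sum_{i\leq j}(\lambda_i-\vartheta)+2Tu'+O(q^{-T}),
\]
with an absolute implied constant. Together with \eqref{eq:fine} and the
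choice of $T$, this gives \eqref{eq:claim}.
\end{proof}

\section{Large values near the central point}\label{sec:central}

In this section $F=\F_q(t)$.

\begin{proposition}\label{prop:exact}
Let $Q=q^\nu$, write $Q-1=c\ell$ with $c$ odd, and put $D=t^{\ell+1}+t$.
Then $\chi_D$ has conductor degree $\ell+2$. Uniformly for
$\sigma\geq1/2$,
\[
 \log L(\sigma,\chi_D)=\frac\ell{2\nu}\log(1+Q^{1-2\sigma})
       +O(Q^{1/2}\log(2\nu)).
\]
\end{proposition}

\begin{proof}
The integer $\ell$ is even and prime to $q$. Hence $D$ is squarefree of
odd degree, its character is ramified at the zeros of $D$ and at infinity,
and $d=\ell$ in \eqref{eq:weil}.

We first show that
\begin{equation}\label{eq:angles}
 e^{2i\nu\theta_j}=-1\qquad(1\leq j\leq\ell).
\end{equation}
Suppose $c=1$. For $z\in\F_{Q^2}$ the value $D(z)=z^Q+z$ is the trace of
$z$ to $\F_Q$. It vanishes for $Q$ elements $z$ and is otherwise a nonzero
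square in $\F_{Q^2}$. Thus $\psi_{2\nu}(\chi_D)=Q^2-Q$, or equivalently
$\sum_je^{2i\nu\theta_j}=-(Q-1)$. The sum has $Q-1$ terms of modulus one,
so each equals $-1$.

For general $c$, the identity $D(t^c)=t^{c-1}(t^Q+t)$ shows that
$(t,y)\mapsto(t^c,t^{(c-1)/2}y)$ is a nonconstant map over $\F_q$ from the
curve $y^2=t^Q+t$ to the curve $y^2=D(t)$. The Jacobian of the second
curve is therefore an isogeny factor of the Jacobian of the first. Its
Frobenius eigenvalues, which are the numbers $q^{1/2}e^{i\theta_j}$, are
among those of the first curve. This proves \eqref{eq:angles}.

Put $N=2\nu$. For each root $\zeta$ of $\zeta^N=-1$, let $\mu_\zeta$ count
the indices $j$ with $e^{i\theta_j}=\zeta$. Every $e^{i\theta_j}/\zeta$ is
an $N$th root of unity, so
\begin{equation}\label{eq:multiplicity}
 \mu_\zeta=\frac1N\sum_{-\nu<k\leq\nu}\zeta^{-k}
       \sum_{j=1}^\ell e^{ik\theta_j}
 =\frac\ell N+O\left(\frac{Q^{1/2}}N\right).
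\end{equation}
Here $k=0$ gives the main term. For $k\ne0$ the inner sum is
$O(q^{|k|/2})$, by \eqref{eq:psi-bounds} and complex conjugation.

Let $r=q^{1/2-\sigma}$. Then $\prod_\zeta(1-\zeta r)=1+r^N$ and
$\sin(\pi/N)\leq|1-\zeta r|\leq2$. Consequently
\[
 \log L(\sigma,\chi_D)=\sum_\zeta\mu_\zeta\log|1-\zeta r|
 =\frac\ell N\log(1+r^N)+O(Q^{1/2}\log N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:central}]
The upper bound is Lemma~\ref{lem:upper}(i). For the lower bound, take
$\nu$ and $\ell$ from Proposition~\ref{prop:divisors} with $n=\log_qX$,
and put $D=t^{\ell+1}+t$. Then $\chi_D\in\XX_F(X)$. Uniformly for
$0\leq A\leq A_0$,
\[
 \frac\ell{2\nu}=\left(\frac12+o(1)\right)\frac{\log X}{\log_2X},\qquad
 Q^{1-2\sigma_A(X)}=e^{-2A}+o(1),\qquad
 Q^{1/2}\log(2\nu)=n^{1/2+o(1)}.
\]
Proposition~\ref{prop:exact} completes the proof.
\end{proof}

\begin{remark}
By \eqref{eq:multiplicity}, these curves of genus $g=\ell/2$ have zeros of
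multiplicity $(1+o(1))g/\log_qg$. The error term in the zero counting
function has jumps of that size. It is therefore not always
$O(\sqrt{g\log g})$, the bound suggested in \cite{AGK}.
\end{remark}

\section{Prime conductors and global function fields}\label{sec:prime}

Let $h_\ell$ be the Dickson polynomial, which is monic of degree $\ell$ and
satisfies $h_\ell(z+z^{-1})=z^\ell+z^{-\ell}$. We keep the notation of
Section~\ref{sec:averages}.

\begin{lemma}\label{lem:dickson}
Let $F=\F_q(t)$. Let $\nu$ be odd, put $Q=q^\nu$ and $\ell=(Q-1)/(q-1)$,
and let $m\geq8\nu$ be an odd multiple of $\nu$.
\begin{enumerate}
\item For every $w\in\WW$, the polynomial $E_w(h_\ell(t))$ is irreducible
of odd degree $m\ell$.
\item One has $\#Z_{2\nu}(h_\ell)\geq(Q^2-1)/(2(q-1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The integer $\ell$ is a sum of $\nu$ odd terms. It is thus an odd divisor
of $q^m-1$, and $\ell<Q\leq q^{K/2}$, as Section~\ref{sec:averages}
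requires.

Choose $z$ with $z^\ell=\omega_w$. Then
$\zeta=z^{q^m-1}=\omega_0^{(q^m-1)/\ell}$ is a primitive $\ell$th root of
unity in $\F_{q^m}$. The $q^m$th power map cyclically permutes the elements
\[
 y_j=\zeta^jz+\zeta^{-j}z^{-1}\qquad(j\bmod\ell).
\]
These are distinct. Indeed, $y_i=y_j$ with $i\ne j$ would give
$z^2=\zeta^{-i-j}$, hence $\omega_w^2=1$ and $\beta_w=\pm2$, whereas
$\beta_w$ has degree $m$. Thus $y_0$ has degree $\ell$ over $\F_{q^m}$.
The field $\F_q(y_0)$ contains $h_\ell(y_0)=\beta_w$, so $y_0$ has degree
$m\ell$ over $\F_q$. Since it is a root of $E_w(h_\ell(t))$, this
proves (i).

For (ii), let $z=a^{q-1}$ with $a\in\F_{Q^2}^\times$. Then
$z^\ell=a^{Q-1}$ satisfies $(z^\ell)^Q=z^{-\ell}$, and so
$h_\ell(z+z^{-1})\in\F_Q$. There are $(Q^2-1)/(q-1)$ such elements $z$,
and at most two give the same value of $z+z^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
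We prove both assertions at once, working over $\F_q(t)$ for (ii). Let
$C_1$ be a large constant, to be chosen before $c$. Let $\nu$ be the least
odd integer with $Q=q^\nu\geq C_1V\log n$. Let $m$ be the largest odd
multiple of $\nu$ with $2\gamma mQ\leq n$.

The hypothesis on $V$ gives
\[
 \frac nQ\gg\frac1{cC_1}\cdot\frac{\log(1/\delta)}\delta,
\]
and $\delta^{-1}\log(1/\delta)/\log n\to\infty$. In particular $Q\leq n$
and $\nu\leq\log n$. It follows that $m\asymp n/Q$ and
$m/\log n\to\infty$. If $c$ is small in terms of $C_1$, then
\begin{equation}\label{eq:K-large}
 K=\lfloor m/4\rfloor\geq3\delta^{-1}\log(1/\delta)\geq2\nu.
\end{equation}

For (i), take $\ell=1$ and $h=t^Q+t$. The polynomials $D_w=E_w(h(t))$ are
squarefree because $h'=1$, and $Z_{2\nu}(h)=U(\F_{Q^2})$. For (ii), take
$\ell=(Q-1)/(q-1)$ and $h=h_\ell$, and apply Lemma~\ref{lem:dickson}.
In both cases
\[
 \deg D_w\leq mQ,\qquad \#Z_{2\nu}(h)\gg Q^2,
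\]
and $\chi_{D_w}$ lies in the required family by Lemma~\ref{lem:family}.

Apply Proposition~\ref{prop:average} with $B=1$. All the main terms are
nonnegative. Since $Q^{2\delta}\leq n^{2\delta}\leq e^{2A_0}$, the term
$k=2\nu$ is $\gg Q/\log n$. By \eqref{eq:K-large} we have
$q^{-K\delta}\leq\delta^3$, so the error is
$O(1+Q\delta^2)=o(Q/\log n)$. Hence
\[
 \frac1{|\WW|}\sum_{w\in\WW}\log L(1/2+\delta,\chi_{D_w})
 \gg\frac Q{\log n}\geq C_1V,
\]
with an implied constant independent of $C_1$. Fix $C_1$ so that the mean
is at least $2V$.

Each logarithm is bounded above by $d\log2\ll n$. The inequality
$L(1/2+\delta,\chi_{D_w})\geq e^V$ therefore holds for $\gg q^m/n$
elements $w$. A polynomial $E_w$ arises from at most $2\ell m\leq n$ of
them. Different $E_w$ give coprime $D_w$, and hence different characters.
We obtain $\gg q^m/n^2$ characters, which exceeds $q^{m/2}$ for large $X$.
Since $m\asymp\log X/(V\log_2X)$, the theorem follows after decreasing $c$
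if necessary.
\end{proof}

\begin{remark}
The $L$-functions in (ii) have only simple zeros. If $P$ is irreducible of
odd degree $e$ and $u=q^{-s}$, then $L(s,\chi_P)$ has degree $e-1$ in $u$,
and
\[
 L(s,\chi_P)\equiv\sum_{f\text{ monic},\ P\nmid f}u^{\deg f}
 \equiv\frac{1-u^e}{1-u}\pmod2.
\]
The right side is squarefree modulo $2$.
\end{remark}

\section{Large values in the open strip}\label{sec:strip}

The degree $m$ in Proposition~\ref{prop:average} has to exceed $\nu$, and
this costs a power of $\log_2X$. To obtain the exact order we keep $m$
bounded and replace cancellation by positivity.

\begin{proof}[Proof of Theorem~\ref{thm:strip}]
The upper bounds are contained in Lemma~\ref{lem:upper}. Put
$\delta=\sigma-1/2$.

For (i), let $m$ be a constant to be chosen. Let $P_1,\dots,P_R$ be the
monic irreducible polynomials of degree $m$, so that $R\gg q^m/m$. Let
$\nu$ be the largest integer such that $Q=q^\nu$ satisfies
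$4\gamma mQ\leq n$. For $i\ne j$, put
\[
 D_{ij}=P_i(t^Q+t)P_j(t^Q+t).
\]
These polynomials are squarefree, and $\chi_{D_{ij}}\in\XX_F(X)$ by
Lemma~\ref{lem:family}. They take values in $\F_Q$ on $\F_{Q^2}$. Since
$\#U(\F_{Q^2})=Q^2+O(Q)$, formula \eqref{eq:points} gives
\begin{equation}\label{eq:bias}
 \psi_{2\nu}(\chi_{D_{ij}})=Q^2+O(mQ).
\end{equation}
For any $k$ and $z\in U(\F_{q^k})$, put
$a_i(z)=\eta_k(P_i(x(z)^Q+x(z)))$. Then
\[
 \sum_{i\ne j}a_i(z)a_j(z)
 =\Bigl(\sum_ia_i(z)\Bigr)^2-\sum_ia_i(z)^2\geq-R.
\]
Summing over $z$ shows that the mean of $\psi_k(\chi_{D_{ij}})$ over the
pairs $i\ne j$ is at least $-O(q^k/R+1)$.

Use \eqref{eq:truncation} with $K=2\nu+m$. We apply \eqref{eq:bias} at
$k=2\nu$ and the last bound at every other $k$. The mean of
$\log L(\sigma,\chi_{D_{ij}})$ is then at least
\begin{align*}
 &\frac{Q^2+O(mQ)}{2\nu Q^{2\sigma}}
 -O\left(\frac{q^{K(1-\sigma)}}{RK}+1+\frac{mQq^{-K\delta}}K\right)\\
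 &\qquad\geq\frac{Q^{2-2\sigma}}{2\nu}
   \bigl\{1-O(mq^{-m\sigma}+mq^{-m\delta})-o(1)\bigr\}.
\end{align*}
The implied constant is independent of $m$. Fix $m$ so large that the
expression in braces eventually exceeds $1/2$. Then $Q\asymp\log X$ and
$\nu\asymp\log_2X$, which proves (i).

Assertion (ii) follows from \eqref{eq:bias} and
Lemma~\ref{lem:coefficient}.

For (iii), let $\nu$ be the largest odd integer with $26\nu Q\leq n$,
where $Q=q^\nu$. Use the polynomials of Lemma~\ref{lem:dickson} with
$m=13\nu$, so that $K\geq3\nu$. Their characters lie in $\Omega(X)$.
In Proposition~\ref{prop:average} with $B=1$, the main term is
$\gg Q^{1-2\delta}/\nu$ and the error is $O(1+Q^{1-3\delta})$. Since
$Q\asymp n/\log n$, the mean is $\gg n^{2-2\sigma}(\log n)^{2\sigma-3}$.
\end{proof}

\section{Large values in every degree}\label{sec:every}

Here $F=\F_q(t)$ and $n$ is the prescribed degree. The degree of
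$E(t^Q+t)$ is a multiple of $Q$. We correct it by a factor that leaves the
bias on $\F_{Q^2}$ intact.

\begin{lemma}\label{lem:correction}
Let $\nu$ be large and even, and put $Q=q^\nu$. For every integer $n$
there is a monic squarefree $B\in\F_q[t]$ such that
\[
 \deg B\equiv n\pmod Q,\qquad \deg B\leq32\nu Q^{3/2},
\]
and $B(z)$ is a square in $\F_{Q^2}$ for all $z\in\F_{Q^2}$.
\end{lemma}

\begin{proof}
Put $T=Q^{1/2}$. Let $R$ be the minimal polynomial of a generator of
$\F_{Q^4}^\times$, so that $\deg R=4\nu$. For $1\leq a<T$ with $a$ prime
to $q$, set
\[
 e_1=aT+1,\qquad e_2=T^3+a,\qquad B_1=R(t^{e_1})R(t^{e_2}).
\]
We have $e_2\equiv e_1T^3\pmod{Q^2-1}$. Therefore
$B_1(z)=R(z^{e_1})^{1+T^3}$ is a square for $z\in\F_{Q^2}$.

Each factor of $B_1$ is squarefree, since $e_1$ and $e_2$ are prime to
$q$. Suppose they have a common root $z$. Then $\xi=z^{e_1}$ generates
$\F_{Q^4}^\times$, and $z^{e_2}=\xi^{q^i}$ for some $0\leq i<4\nu$. Hence
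\[
 e_2\equiv e_1q^i\pmod{T^8-1}.
\]
If $i\leq2\nu$, both sides are smaller than the modulus and so are equal.
This is impossible, because $e_2$ is prime to $q$ and exceeds $e_1$. If
$i>2\nu$, the same reasoning gives $e_2q^{4\nu-i}=e_1$, which is also
impossible. Thus $B_1$ is squarefree.

Its degree is $4\nu(T^3+1+a(T+1))\leq12\nu T^3$. As $a$ varies, this
increases in steps of at most $8\nu(T+1)$ through a range longer than
$2Q$. We may therefore choose $a$ so that
\[
 n-\deg B_1\equiv m_1\pmod Q\quad\text{with}\quad T\leq m_1\leq10\nu T.
\]
There are more than $\deg B_1$ monic irreducible polynomials of degree
$m_1$. Choose one, say $P$, that does not vanish at $z^{Q+1}$ for any root
$z$ of $B_1$. Then $P(t^{Q+1})$ is squarefree and coprime to $B_1$, and it
maps $\F_{Q^2}$ into $\F_Q$. Its degree is congruent to $m_1$ modulo $Q$
and is at most $20\nu T^3$. Take $B=B_1P(t^{Q+1})$.
\end{proof}

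\begin{proof}[Proof of Theorem~\ref{thm:every-degree}]
Let $\nu$ be the largest even integer with $64\nu Q^{3/2}\leq n$, where
$Q=q^\nu$. Then $Q\asymp(n/\log n)^{2/3}$. Take $B$ from
Lemma~\ref{lem:correction}, and put
\[
 m=\frac{n-\deg B}Q\geq\frac n{2Q},\qquad \ell=1,\qquad h=t^Q+t.
\]
At most $n$ irreducible polynomials $E$ are such that $E(h(t))$ has a root
in common with $B$. They account for at most $2mn\leq q^{m/2}$ elements
$w$, which we omit from $\WW$. Every remaining $D_w=B(t)E_w(h(t))$ is
monic and squarefree of degree $n$, and takes square values on $\F_{Q^2}$.
Hence $\psi_{2\nu}(\chi_{D_w})=Q^2+O(n)\sim Q^2$. By
Lemma~\ref{lem:coefficient}, the bound on the critical line holds for all
these polynomials.

Now apply Proposition~\ref{prop:average} with $\delta=\sigma-1/2$. Its
error is $O(1)$, and the term $k=2\nu$ is asymptotic to
$Q^{2-2\sigma}/(2\nu)$. To bound the other terms, put $e=\gcd(k,2\nu)$.
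The kernel of the additive map $h$ on $\F_{q^k}$ lies in $\F_{q^e}$.
If it is nonzero, it is a line over $\F_{q^e}\cap\F_Q$, and this subfield
is proper because $h$ has no nonzero root in $\F_Q$. The kernel thus has
at most $q^{e/2}$ elements. It follows that $\#Z_k(h)\leq q^{(k+e)/2}$,
and the $k$th term has modulus at most $q^{e/2-k\delta}/k$.

If $2\nu\nmid k$, then $e\leq\min\{k,\nu\}$ and
$q^{e/2-k\delta}\leq Q^{1-\sigma}$. These terms contribute
$O(Q^{1-\sigma}\log n)$. The multiples of $2\nu$ other than $2\nu$ itself
contribute $O(Q^{1-4\delta})$. Both amounts are $o(Q^{2-2\sigma}/\nu)$.
Some $w\in\WW$ therefore satisfies
\[
 \log L(\sigma,\chi_{D_w})\gg\frac{Q^{2-2\sigma}}\nu
 \gg\frac{n^{4(1-\sigma)/3}}{(\log n)^2}.\qedhere
\]
\end{proof}

\end{document}
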